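\documentclass[11pt,twoside,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Ok{{\mathcal O}}
\def\A{{\mathcal A}}
\def\T{{\mathcal T}}
\def\K{{\mathcal K}}
\def\bX{{\mathbf X}}
\def\wH{{\widehat H}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Green forms and fundamental cycles on Berkovich spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a Poincar\'e-Lelong formula for the fundamental cycle of an arbitrary
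pure-dimensional analytic subspace of a smooth Berkovich space: every cycle has
a Green form in the calculus of Chambert-Loir and Ducros. No model, resolution
of singularities, or complete intersection hypothesis is used. On algebraic
varieties these Green forms admit pull-backs and a commutative and associative
star product, and there are arithmetic Chow rings in all codimensions. Over
$\C_\ell$ we also solve the Poincar\'e-Lelong equation without remainder for
all cycles that are algebraically equivalent to zero.
\end{abstract}

\maketitle

\section{Introduction}

For a meromorphic function $f$ on a complex manifold, the
\emph{Poincar\'e-Lelong formula} produces the divisor of $f$, multiplicities
included, from the potential $\log|f|$. There are two kinds of extensions to a
subspace $Z$ of arbitrary codimension. L\"ark\"ang and Wulcan, \cite{LW},
recover the fundamental cycle of $Z$ from the residue current of a locally free
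resolution of $\Ok_Z$. Gillet and Soul\'e, \cite{GS}, recover it up to a smooth
remainder from a potential, a \emph{Green form}. Green forms and their products
make up the archimedean part of arithmetic intersection theory.

To treat the finite places in the same way, Chambert-Loir and Ducros,
\cite{CLD}, building on work of Lagerberg, \cite{Lag}, introduced real smooth
$(a,b)$-forms and currents on Berkovich spaces, with operators $d'$ and $d''$
in place of $\partial$ and $\bar\partial$. They proved that
\begin{equation}\label{eqpl}
d'd''[\log|f|]=[\dv f].
\end{equation}
The complex constructions in higher codimension rest on Hermitian curvature or
elliptic regularity, and neither is available in this calculus. As far as we
know, it has been open whether a general cycle of codimension at least two has
a Green current at all. In this paper we show that it always has a Green form.

Let $K$ be an algebraically closed field, of any characteristic, that is
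complete for a non-trivial non-archimedean absolute value. Let $X$ be a smooth
(in particular boundaryless), Hausdorff and paracompact $K$-analytic space of
pure dimension $n$. A \emph{cycle} of codimension $p$ is a locally finite sum
$Z=\sum m_iZ_i$ of irreducible closed analytic subsets of codimension $p$. We
allow some of the integers $m_i$ to be zero, and we put $|Z|=\bigcup Z_i$ and
\[
[Z](\eta)=\int_Z\eta=\sum m_i\int_{Z_i}\eta .
\]
A closed analytic subspace of pure codimension $p$, reduced or not, gives such
a cycle, its \emph{fundamental cycle}, in which the $m_i$ are the geometric
multiplicities.

A smooth form of bidegree $(n-p+1,n-p+1)$ vanishes in a neighbourhood of $|Z|$,
see Proposition~\ref{propdim}. Hence every smooth $(p-1,p-1)$-form $g$ on
$X\setminus|Z|$ defines a current $[g]$ on $X$, without any growth condition.
Our main result extends \eqref{eqpl} as follows.

\begin{thm}\label{thmmain}
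Let $Z$ be a cycle of codimension $p\geq1$ on $X$, and let $\Omega$ be a
neighbourhood of $|Z|$. There are a smooth $(p-1,p-1)$-form $g$ on
$X\setminus|Z|$ and a smooth closed $(p,p)$-form $\omega$ on $X$, both
vanishing outside $\Omega$, such that
\begin{equation}\label{eqmain}
d'd''[g]+[Z]=[\omega].
\end{equation}
\end{thm}

The construction singles out a canonical family of solutions $(\omega,g)$ of
\eqref{eqmain}, and we reserve the name \emph{Green form} for its members, see
Definition~\ref{dfgreen}. Modulo $\im d'+\im d''$, two Green forms for $Z$
differ by a form that is smooth on all of $X$. We often write $g_Z$ for the
pair $(\omega_Z,g_Z)$. In Section~\ref{ssectstar} we define a commutative and
associative product $*$ of such pairs.

\begin{thm}\label{thmstar}
Let $X$ be the analytification of a smooth variety $\bX$, and let $g_Z$ and
$g_W$ be Green forms for algebraic cycles $Z$ and $W$ of codimensions $p$ and
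$q$.
\begin{enumerate}
\item[(a)] If $|Z|$ and $|W|$ intersect properly, then $g_Z*g_W$ is a Green
form for the intersection product $Z\cdot W$.
\item[(b)] If $\phi:\bX'\to\bX$ is a morphism of smooth varieties and
$\phi^{-1}|Z|$ has pure codimension $p$, then $\phi^*g_Z$ is a Green form for
$\phi^*Z$.
\item[(c)] If $\bX$ is proper, $p+q=n+1$, and $|Z|\cap|W|=\emptyset$, then
\begin{equation}\label{eqrecip}
\int_Xg_Z*g_W=\int_Wg_Z+\int_X\omega_Z\wedge g_W
=\int_Zg_W+\int_X\omega_W\wedge g_Z.
\end{equation}
\end{enumerate}
\end{thm}

Thus there is an analytic local intersection number for any two disjoint cycles
whose codimensions add up to $n+1$. The formal structure of \cite{GS} carries
over as well, with integer coefficients. Let $\A^{a,b}$ be the sheaf of smooth
$(a,b)$-forms, let
$\widetilde\A^{a,b}(X)=\A^{a,b}(X)/(\im d'+\im d'')$, and let $\K_p$ be the
$p$th Milnor $K$-sheaf.

\begin{thm}\label{thmring}
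There is a contravariant functor $\bX\mapsto\widehat{\CH}{}^*(\bX)$ from smooth
varieties to commutative graded rings, with natural exact sequences
\begin{equation}\label{eqseq}
H^{p-1}(\bX,\K_p)\to\widetilde\A^{p-1,p-1}(X)\xrightarrow{a}
\widehat{\CH}{}^p(\bX)\xrightarrow{z}\CH^p(\bX)\to0
\end{equation}
and a natural map $\omega$ from $\widehat{\CH}{}^p(\bX)$ to closed
$(p,p)$-forms. The maps $z$ and $\omega$ are ring homomorphisms,
$\omega(a(v))=d'd''v$, and $a(v)\,x=a(v\wedge\omega(x))$. Every cycle $Z$ in
the class $z(x)$ has a Green form with $\omega_Z=\omega(x)$.
\end{thm}

Over the fields that occur in arithmetic the remainder in \eqref{eqmain} can
often be removed.

\begin{thm}\label{thmflat}
Let $K$ be the completed algebraic closure of a non-archimedean local field,
for instance $\C_\ell$, and let $\bX$ be a smooth proper variety. Every cycle
$Z$ that is algebraically equivalent to zero has a Green form with
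$\omega_Z=0$, so that
\[
d'd''[g_Z]+[Z]=0.
\]
If $W$ is another such cycle, disjoint from $Z$, and the codimensions add up to
$n+1$, then $\langle Z,W\rangle=\int_Wg_Z$ does not depend on the choice of
such a $g_Z$, and $\langle Z,W\rangle=\langle W,Z\rangle$.
\end{thm}

The pairing is the one obtained from N\'eron's local symbols by
correspondences, see Example~\ref{exneron}.

Special cases of these results, and related ones, are known. For divisors
Theorem~\ref{thmmain} follows from \cite{CLD}. Gubler and K\"unnemann,
\cite{GK}, enlarged the smooth forms to $\delta$-forms and defined star
products with divisors, which gives Green currents for intersections of
divisors. Mihatsch, \cite{Mih}, constructed Green $\delta$-forms from formal
models that are complete intersections. Bloch, Gillet and Soul\'e, \cite{BGS},
have a theory for all cycles, in which forms and currents are limits of Chow
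groups of special fibres. It requires a discrete valuation and assumes
resolution of singularities for models. In that framework Dubocs, \cite{Dub},
recently treated zero loci of regular sections.

The result closest to ours is cohomological. Liu, \cite{Liu}, used Milnor
$K$-sheaves to attach to an algebraic cycle a class in $d''$-cohomology, and
showed that it computes the integrals of $d''$-closed forms over the cycle. We
use these sheaves in the same way. The comparison is made in
Section~\ref{sectrel}.

\smallskip

The proof of Theorem~\ref{thmmain} is in Section~\ref{sectproofs}. Its first
ingredient, Lemma~\ref{lmasteinberg}, is a multiplicative map from the sheaves
$\K_p$ to a complex of smooth forms that computes $d'd''$-cohomology. The
complex is the Thom-Whitney model of the real Deligne complex, cf.\ \cite{BW},
and the formula for the map is the one for the archimedean regulator, cf.\
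\cite{Gon}. Over $\C$ that formula respects the Steinberg relation only up to
the differential of a dilogarithm. Here it respects it exactly, because the
tropicalization of $x+y=1$ is a union of three rays through the origin. A
Gersten resolution on $X$ then gives each cycle a class with supports. Reading
Green forms as representatives of such a class, and the formula for $*$, are
ideas of Burgos, \cite{Bur}. To identify the resulting current we follow the
plan of \cite{LW}: it does not depend on the choices made, a dimension
principle reduces the computation to generic points of $|Z|$, and there it can
be done explicitly.

Two questions are left open. We do not compare our Green forms with the
currents of \cite{BGS} defined by models, and we do not know whether
Theorem~\ref{thmflat} holds for all homologically trivial cycles.

\section{Preliminaries}\label{sectprel}

Throughout, $K$ and $X$ are as in the introduction, and affinoid means strictly
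affinoid. For the basic facts on analytic spaces we refer to \cite{Ber,Duc}.
Each point of $X$ has a basis of affinoid neighbourhoods and a basis of
paracompact open neighbourhoods. The complement of a closed analytic subset is
an $F_\sigma$-set, so it is again paracompact. The non-smooth points of a
reduced analytic subspace of $X$ form a nowhere dense analytic subset of it.

\subsection{Forms and currents}

We recall what we need from \cite{CLD}, see also \cite{Gub}. A \emph{chart}
consists of invertible functions $f_1,\dots,f_m$ and a polyhedral set
$P\subset\R^m$ that contains the image of $(\log|f_1|,\dots,\log|f_m|)$. A
smooth form is locally the pull-back under a chart of an expression
$\sum\phi_{IJ}(x)\,d'x_I\wedge d''x_J$ with smooth coefficients. The pull-back
is zero if the expression restricts to zero on each polyhedron of $P$. The
forms make up a sheaf $\A$ of graded-commutative algebras, functorial in $X$,
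with anticommuting differentials $d'$ and $d''$. We say \emph{closed} for
closed under $d'+d''$. If $f$ is invertible, then $d'd''\log|f|=0$.

Smooth partitions of unity exist on paracompact open sets, \cite[\S3.3]{CLD}.
In particular, two disjoint closed sets are separated by a smooth function that
is $0$ near one of them and $1$ near the other.

A \emph{test form} is a smooth form with compact support. On a boundaryless
space $Y$ of pure dimension $k$, test forms of bidegree $(k,k)$ can be
integrated, and Stokes' formula $\int_Yd'\xi=\int_Yd''\xi=0$ holds for test
forms $\xi$ of the appropriate bidegrees, \cite[\S3.12]{CLD}. We use
\eqref{eqpl}, \cite[\S4.6]{CLD}, only when $Y$ and $\dv f$ are smooth. It says
that
\begin{equation}\label{eqpl2}
\int_Y\log|f|\,d'd''\eta=\int_{\dv f}\eta
\end{equation}
for all test forms $\eta$ of bidegree $(k-1,k-1)$.

The following \emph{dimension principle} is proved in \cite[\S3.2]{CLD}.

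\begin{prop}\label{propdim}
Let $S\subset X$ be a closed analytic subset. A smooth $(a,b)$-form on $X$ with
$\max(a,b)>\dim S$ vanishes in a neighbourhood of $S$.
\end{prop}

The reason is that a small neighbourhood of a point of $S$ has an image of
dimension at most $\dim S$ under a given chart. So the neighbourhood depends
only on the charts that define the form. It follows that the functional $[g]$
in the introduction is continuous in the sense required of currents in
\cite{CLD}.

\subsection{Milnor $K$-sheaves}

On $X$, or on a variety with its Zariski topology, $\K_*$ is the quotient of
the tensor algebra of $\Ok^*$ by the ideal generated by the elements
$f\otimes(1-f)$, where $f$ and $1-f$ are invertible. It is graded-commutative,
since all residue fields are infinite.

For an excellent regular $K$-algebra $R$ let $C_p^\bullet(R)$ be the
\emph{Gersten complex},
\[
C^i_p(R)=\bigoplus_{\operatorname{ht}\mathfrak q=i}
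K^M_{p-i}(\kappa(\mathfrak q)).
\]
Its last term is the group of cycles of codimension $p$, and its last
differential sends a rational function to its divisor. The complex is
functorial for flat ring homomorphisms, and multiplication by a unit of $R$
defines, up to signs, a morphism $C^\bullet_p(R)\to C^\bullet_{p+1}(R)$, see
\cite{Rost} and \cite[\S49]{EKM}. We need the following theorem of Kerz,
\cite{Kerz}.

\begin{prop}\label{propgersten}
If $R$ is moreover local, then $C^\bullet_p(R)$ is a resolution of $K^M_p(R)$.
\end{prop}

On a variety this gives \emph{Bloch's formula}. For its compatibilities see
\cite{Gil,Rost}.

\begin{prop}\label{propbloch}
Let $S$ be a closed subset of a smooth variety $\bX$. Then $H^p_S(\bX,\K_p)$ is
the group of cycles of codimension $p$ in $\bX$ with support in $S$, modulo
rational equivalence on $S$. Pull-back in cohomology corresponds to pull-back
of cycle classes. The cup product corresponds to the intersection product, up
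to a sign that depends only on the codimensions.
\end{prop}

\section{The $d'd''$-class of a cycle}\label{sectclass}

\subsection{The complexes $\T(p)$}

Let $t$ be a real variable. We consider sections $\theta=a(t)+dt\wedge b(t)$ of
$\A\otimes\R[t,dt]$, with the total differential $d=d'+d''+d_t$, and we write
$\theta(0)=a(0)$ and $\theta(1)=a(1)$. Let
$F'^p=\bigoplus_{i\geq p}\A^{i,j}$ and $F''^p=\bigoplus_{j\geq p}\A^{i,j}$, and
put
\[
\T(p)=\{\theta:\ \theta(0)\in F'^p,\ \theta(1)\in F''^p\}.
\]
This is a bounded complex of fine sheaves, and $\T(p)\T(q)\subset\T(p+q)$. We
call $\theta$ \emph{constant} if it is a section of $\A$. The constant sections
of $\T(p)$ are those of $F'^p\cap F''^p$. There are none in degrees below $2p$
except $0$, and in degree $2p$ they are the $(p,p)$-forms.

With $I\theta=\int_0^1b(t)\,dt$ we have
\begin{equation}\label{eqhomotopy}
dI\theta+Id\theta=\theta(1)-\theta(0).
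\end{equation}
For $\beta\in\T^{2p-1}(p)$ let $G\beta$ be the $(p-1,p-1)$-component of
$I\beta$. For a $(p-1,p-1)$-form $g$ let
\[
\Lambda g=d(tg)-d'g=dt\wedge g+t\,d''g-(1-t)\,d'g\in\T^{2p-1}(p).
\]
Then $G\Lambda g=g$ and $d\Lambda g=d'd''g$.

\begin{lma}\label{lmareduce}
The following holds for sections over any open set $U$.
\begin{enumerate}
\item[(a)] Every closed section of $\T^{2p}(p)$ is cohomologous to a closed
$(p,p)$-form.
\item[(b)] If $\beta\in\T^{2p-1}(p)$ and $d\beta$ is constant, then
$d\beta=d'd''G\beta$. The maps $G$ and $\Lambda$ induce mutually inverse
isomorphisms between the space of such $\beta$ modulo $d\T^{2p-2}(p)$ and
$\widetilde\A^{p-1,p-1}(U)$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $\theta=a+dt\wedge b$ be a closed section of $\T(p)$, and assume that
\begin{equation}\label{eqsplit}
I\theta=\gamma'+\gamma''+d\zeta,\qquad
\gamma'\in F'^p,\quad\gamma''\in F''^p,\quad\zeta\in\A.
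\end{equation}
Put $\kappa=\int_0^tb-\gamma'-d(t\zeta)$. Since $\kappa(0)=-\gamma'$ and
$\kappa(1)=\gamma''$, this is a section of $\T(p)$. Since $\theta$ is closed,
$d\int_0^tb=\theta-\theta(0)$. Hence $\theta-d\kappa=\theta(0)+d\gamma'$ is
constant.

If $\theta$ has degree $2p$, then $I\theta$ has degree $2p-1$ and
\eqref{eqsplit} holds with $\zeta=0$. This proves (a). If $\theta$ has degree
$2p-1$ and $G\theta=d'\zeta_1+d''\zeta_2$, then \eqref{eqsplit} holds with
$\zeta=\zeta_1+\zeta_2$, and so $\theta$ is exact. Conversely, $G$ maps exact
sections into $\im d'+\im d''$ by \eqref{eqhomotopy}. Thus a closed section of
degree $2p-1$ is exact if and only if its image under $G$ lies in
$\im d'+\im d''$.

Now let $d\beta=\omega$ be constant. The $(p,p-1)$-component of
\eqref{eqhomotopy} is
\[
\beta(0)^{p,p-1}=-d'G\beta-d''(I\beta)^{p,p-2}.
\]
As $\omega=d(\beta(0))$ and $\beta(0)\in F'^p$, we get
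$\omega=d''\beta(0)^{p,p-1}=d'd''G\beta$. So $\beta-\Lambda G\beta$ is closed,
and it is killed by $G$. By the criterion just proved it is exact, and so is
$\Lambda g$ for $g\in\im d'+\im d''$. This gives (b).
\end{proof}

Let $S\subset X$ be a closed analytic subset, possibly $X$ itself. We let
$\wH^p_S(X)$ be the space of pairs $(\omega,g)$, where $\omega$ is a closed
$(p,p)$-form on $X$, $g\in\widetilde\A^{p-1,p-1}(X\setminus S)$, and
$d'd''g=\omega$ on $X\setminus S$. For a $(p-1,p-1)$-form $v$ on $X$ we put
$a(v)=(d'd''v,v)$.

Since $\T(p)$ is fine, the hypercohomology $H^{2p}_S(X,\T(p))$ consists of the
pairs $(\alpha,\beta)$, where $\alpha$ is a closed section of degree $2p$ on
$X$ and $d\beta=\alpha$ on $X\setminus S$, modulo the pairs
$(d\kappa,\kappa+d\kappa')$ with $\kappa$ defined on $X$ and $\kappa'$ on
$X\setminus S$. Let $c(\omega,g)$ be the class of $(\omega,\Lambda g)$.

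\begin{lma}\label{lmapairs}
The sequence
\[
\A^{p-1,p-1}(X)\xrightarrow{a}\wH^p_S(X)\xrightarrow{c}H^{2p}_S(X,\T(p))\to0
\]
is exact.
\end{lma}

\begin{proof}
Given $(\alpha,\beta)$, we may assume by Lemma~\ref{lmareduce}(a) that $\alpha$
is constant, and then by part (b) that $\beta=\Lambda g$. So $c$ is surjective.
The pair $(d\Lambda v,\Lambda v)$ has class zero, so $ca=0$. If
$(\omega,\Lambda g)=(d\kappa,\kappa+d\kappa')$, then
$(\omega,g)=a(G\kappa)$ by part (b).
\end{proof}

In particular $H^{2p}(X,\T(p))$ is the space of closed $(p,p)$-forms modulo
$d'd''\A^{p-1,p-1}(X)$.

\subsection{The star product}\label{ssectstar}

Let $x_1=(\omega_1,g_1)\in\wH^p_{S_1}(X)$ and
$x_2=(\omega_2,g_2)\in\wH^q_{S_2}(X)$, and put
$X'=X\setminus(S_1\cap S_2)$. On $X'$ choose a smooth function $\sigma$ that is
$0$ near $S_1$ and $1$ near $S_2$, and a smooth form $v$ that equals $g_1$ near
$S_2$, for instance $v=\sigma g_1$. We define
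\begin{equation}\label{eqstar}
x_1*x_2=\big(\omega_1\wedge\omega_2,\
v\wedge\omega_2+(\omega_1-d'd''v)\wedge g_2\big)\in\wH^{p+q}_{S_1\cap S_2}(X).
\end{equation}
The second entry is smooth on $X'$, because $\omega_1-d'd''v$ vanishes near
$S_2$.

\begin{lma}\label{lmastar}
The product \eqref{eqstar} is well defined, bilinear, commutative and
associative. Moreover $a(v)*x_2=a(v\wedge\omega_2)$ and
$c(x_1*x_2)=c(x_1)\cup c(x_2)$.
\end{lma}

\begin{proof}
Put $\beta_i=\Lambda g_i$. For a section $\nu$ of $\T^{2p-1}(p)$ on $X'$ that
equals $\beta_1$ near $S_2$, let
\[
B(\nu)=\nu\,\omega_2+(\omega_1-d\nu)\,\beta_2.
\]
Then $dB(\nu)=\omega_1\omega_2$, and the second entry of \eqref{eqstar} is
$GB(\Lambda v)$. If $\nu'$ vanishes near $S_2$, then
$B(\nu+\nu')-B(\nu)=-d(\nu'\beta_2)$. If $\beta_2$ is changed by $d\kappa$,
then $B(\nu)$ is changed by $d((\omega_1-d\nu)\kappa)$. By
Lemma~\ref{lmareduce}, the product therefore depends neither on $v$ nor on the
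representative of $g_2$, and it is also given by
\begin{equation}\label{eqcup}
B(\sigma\beta_1)=\sigma\beta_1\omega_2+(1-\sigma)\omega_1\beta_2
-d\sigma\,\beta_1\beta_2.
\end{equation}
This expression is unchanged when the indices are interchanged and $\sigma$ is
replaced by $1-\sigma$. So the product is commutative and does not depend on
the representative of $g_1$. It is clearly bilinear, and \eqref{eqcup} is the
usual formula for the cup product with supports in a sheaf of fine differential
graded algebras. The formula for $a(v)*x_2$ is immediate from \eqref{eqstar}.

For associativity let $x_3$ be a third pair. We may remove
$S_1\cap S_2\cap S_3$ from $X$, since the second entries are only defined on
its complement. Take a partition of unity $\rho_1,\rho_2,\rho_3$ subordinate to
the sets $X\setminus S_i$, and put $\chi_i=\psi(\rho_i)$, where $\psi$ is $1$
near $0$ and vanishes on $[1/4,\infty)$. Then $\chi_i=1$ near $S_i$, and the
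three supports have no common point. We have
$x_i=x_i'+a((1-\chi_i)g_i)$, where $x_i'$ is represented by forms with support
in $\supp\chi_i$. By commutativity and the formula for products with $a(v)$,
the two bracketings agree on every term that contains some $a(v)$. By
\eqref{eqcup}, both bracketings of $x_1'*x_2'*x_3'$ are represented by forms
with support in $\bigcap\supp\chi_i=\emptyset$.
\end{proof}

\subsection{Symbols}

For an invertible function $f$ put $\lambda(f)=\Lambda(\log|f|)$. This is a
closed section of $\T^1(1)$, and $\lambda(fh)=\lambda(f)+\lambda(h)$.

\begin{lma}\label{lmasteinberg}
If $f$ and $1-f$ are invertible, then $\lambda(f)\lambda(1-f)=0$. Hence
$\{f_1,\dots,f_p\}\mapsto\lambda(f_1)\cdots\lambda(f_p)$ defines a morphism of
sheaves of differential graded rings
\[
\lambda:\bigoplus_p\K_p[-p]\to\bigoplus_p\T(p).
\]
\end{lma}

\begin{proof}
By the ultrametric inequality, $(x,y)=(\log|f|,\log|1-f|)$ takes values in the
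union of the rays
\[
\{x=0,\ y\leq0\},\qquad\{y=0,\ x\leq0\},\qquad\{x=y\geq0\}.
\]
The product $\lambda(f)\lambda(1-f)$ is the pull-back of
$\Lambda x\wedge\Lambda y$ under this chart. On each of the first two rays one
factor restricts to zero. On the third the two factors have the same
restriction, which has odd degree and therefore square zero. So every
coefficient of the product, as a polynomial in $t$ and $dt$, is the zero form.
\end{proof}

\subsection{The fundamental class}

For an affinoid domain $V\subset X$ the ring $\Ok(V)$ is excellent and regular,
and restriction to a smaller affinoid domain is flat, see \cite{Duc}. Let
$\mathcal C_p^\bullet$ be the complex of sheaves on $X$ associated with
\[
U\mapsto\varprojlim_{V\subset U}C_p^\bullet(\Ok(V)).
\]

\begin{lma}\label{lmagersten}
The complex $\mathcal C_p^\bullet$ is a resolution of $\K_p$.
\end{lma}

\begin{proof}
Its stalk at $x$ is the direct limit of the complexes $C^\bullet_p(\Ok(V))$
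over the affinoid neighbourhoods $V$ of $x$. Let $\mathfrak p\subset\Ok(V)$ be
the prime ideal of functions that vanish at $x$. A prime
$\mathfrak q\not\subset\mathfrak p$ contains a function that is invertible on a
smaller neighbourhood, so the summand at $\mathfrak q$ maps to zero in the
limit. We may therefore replace $\Ok(V)$ by $\Ok(V)_{\mathfrak p}$. The limit
of these local rings is $\Ok_{X,x}$, and Proposition~\ref{propgersten} applies
to each of them.
\end{proof}

A cycle $Z$ of codimension $p$ gives a compatible family of cycles on the rings
$\Ok(V)$, and thus a section of the last term $\mathcal C^p_p$ with support in
$|Z|$. Through the inclusion $\mathcal C^p_p[-p]\to\mathcal C_p^\bullet$ and
Lemma~\ref{lmagersten} we obtain a class
\[
\{Z\}\in H^p_{|Z|}(X,\K_p)=H^{2p}_{|Z|}(X,\K_p[-p]).
\]
This does not require the sheaves $\mathcal C^i_p$ to be acyclic. The class is
additive in $Z$ and commutes with restriction to open sets. We are free to
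multiply it by a sign that depends only on $p$, and the next lemma fixes these
signs.

\begin{lma}\label{lmasigns}
The signs can be chosen so that the following holds for every analytic function
$f$ that is nowhere a zero divisor.
\begin{enumerate}
\item[(a)] $\lambda\{\dv f\}=c(0,-\log|f|)$.
\item[(b)] If $Y$ is a cycle of positive codimension and $f$ vanishes
identically on no component of $|Y|$, then
$\{\dv(f|_Y)\}=\{Y\}\cup\{\dv f\}$.
\end{enumerate}
\end{lma}

\begin{proof}
In this proof $\pm$ denotes signs that depend only on the codimension. Let
$H=\{f=0\}$, and let $Y$ have codimension $p-1\geq0$. The function $f|_Y$ is a
section of $\mathcal C^{p-1}_p$ on $X$ with support in $|Y|$, and its
differential is the cycle $\dv(f|_Y)$. On $X\setminus H$ it is a cocycle, and
there it represents $\pm\{Y\}\cup f$, since multiplication by a unit is a
morphism of Gersten complexes. Hence the connecting homomorphism
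\[
\delta:H^{p-1}_{|Y|\setminus H}(X\setminus H,\K_p)\to H^p_{|Y|\cap H}(X,\K_p)
\]
satisfies $\delta(\{Y\}\cup f)=\pm\{\dv(f|_Y)\}$.

For $Y=X$ this says that $\{\dv f\}=\pm\delta f$. Since $\lambda$ commutes with
$\delta$, and $\delta\lambda(f)$ is the class of $\pm(0,\lambda(f))$, we can
choose the sign for $p=1$ so that (a) holds. In general
$\delta(\{Y\}\cup f)=\pm\{Y\}\cup\delta f$, so (b) holds after an inductive
choice of the signs for $p\geq2$.
\end{proof}

\begin{df}\label{dfgreen}
The \emph{$d'd''$-class} of $Z$ is
$\cl(Z)=\lambda\{Z\}\in H^{2p}_{|Z|}(X,\T(p))$. A \emph{Green form} for $Z$ is
a pair $(\omega,g)\in\wH^p_{|Z|}(X)$ with $c(\omega,g)=\cl(Z)$.
\end{df}

By Lemma~\ref{lmapairs}, every cycle has a Green form, and it is unique up to
the pairs $a(v)$. It remains to show that Green forms satisfy \eqref{eqmain}.

\section{Proofs of Theorems~\ref{thmmain}, \ref{thmstar}
and~\ref{thmring}}\label{sectproofs}

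Let $S$ be a closed analytic subset with $\dim S\leq n-p$, and let
$x=(\omega,g)\in\wH^p_S(X)$. If $\eta$ is a test form of bidegree $(n-p,n-p)$,
then $d'd''\eta$ has compact support in $X\setminus S$ by
Proposition~\ref{propdim}. We define the \emph{residue} of $x$ by
\[
(\res x)(\eta)=\int_X\omega\wedge\eta-\int_{X\setminus S}g\wedge d'd''\eta.
\]
Equation \eqref{eqmain} says that $\res x=[Z]$.

\begin{lma}\label{lmaindep}
The current $\res x$ depends only on $c(x)$.
\end{lma}

\begin{proof}
If $g=d'\zeta$ on $X\setminus S$, then
$g\wedge d'd''\eta=d'(\zeta\wedge d'd''\eta)$. This has integral zero by
Stokes' formula, because $\zeta\wedge d'd''\eta$ is a test form on
$X\setminus S$. The same applies to $g=d''\zeta$, so $\res x$ is well defined.
Two applications of Stokes' formula on $X$ give $\res a(v)=0$. Now use
Lemma~\ref{lmapairs}.
\end{proof}

\begin{lma}\label{lmagood}
Let $f_1,\dots,f_p$ be analytic functions on $X$ with everywhere linearly
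independent differentials, and let $Y_k=\{f_1=\dots=f_k=0\}$. Then every Green
form for $Y_k$ has residue $[Y_k]$.
\end{lma}

\begin{proof}
By Lemma~\ref{lmaindep} it is enough to consider one Green form. The case
$k=1$ follows from Lemma~\ref{lmasigns}(a) and \eqref{eqpl2}.

Let $k\geq2$, and write $Y=Y_{k-1}$, $f=f_k$ and $H=\{f=0\}$. Let $(\omega,g)$
be a Green form for $Y$. By Lemmas~\ref{lmastar} and~\ref{lmasigns},
$x=(\omega,g)*(0,-\log|f|)$ is a Green form for $Y_k$. On $X'=X\setminus Y_k$
take a smooth function $\sigma$ that is $0$ near $Y$ and $1$ near $H$, and put
\[
(\omega',g')=(\omega,g)-a(\sigma g)
=\big(\omega-d'd''(\sigma g),\,(1-\sigma)g\big).
\]
This is a Green form for $Y\cap X'$ on $X'$, and both entries have support in
$\supp(1-\sigma)$. By \eqref{eqstar}, $x=(0,-\log|f|\,\omega')$.

Let $\eta$ be a test form on $X$ of bidegree $(n-k,n-k)$. Choose a smooth
function $\chi$ on $X'$ that is $0$ near $H$ and $1$ near $\supp(1-\sigma)$.
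Since $d'd''\eta$ has compact support in $X'$,
\[
\xi=\chi\log|f|\,d'd''\eta
\]
is a test form on $X'$. Near $\supp(1-\sigma)$ we have
$d'd''\xi=d'd''\log|f|\wedge d'd''\eta=0$, and so $g'\wedge d'd''\xi=0$. The
induction hypothesis on $X'$ now gives
\[
(\res x)(\eta)=\int_{X'}\omega'\wedge\xi=\res(\omega',g')(\xi)
=\int_Y\xi=\int_Y\log|f|\,d'd''\eta.
\]
By \eqref{eqpl2} on $Y$, the last integral equals $\int_{Y_k}\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Let $x=(\omega,g)$ be any Green form for $Z$, and let $\eta$ be a test form of
bidegree $(n-p,n-p)$. The singular locus of $|Z|$ has dimension less than
$n-p$, so $\eta$ vanishes near it by Proposition~\ref{propdim}. Each point of
$\supp\eta$ therefore has a paracompact open neighbourhood that either misses
$|Z|$, or on which $Z=mY_p$ with $Y_p$ as in Lemma~\ref{lmagood}. On a
neighbourhood of the first kind $x=a(g)$, so $\res x=0$. On one of the second
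kind $c(x)=m\cl(Y_p)$, so $\res x=m[Y_p]$ by Lemmas~\ref{lmaindep}
and~\ref{lmagood}. A partition of unity shows that
$(\res x)(\eta)=\int_Z\eta$, which is \eqref{eqmain}.

Finally, let $\chi$ be a smooth function with support in $\Omega$ that is $1$
near $|Z|$. Then $x-a((1-\chi)g)$ is a Green form for $Z$ that vanishes outside
$\Omega$.
\end{proof}

\begin{remark}
For a given test form $\eta$ we can choose $\Omega$ disjoint from the support
of $d'd''\eta$. Then $\int_X\omega\wedge\eta=\int_Z\eta$ exactly. So $[Z]$ is a
weak limit of smooth closed forms, and on each test form the limit is attained.
\end{remark}

From now on $X$ is the analytification of a smooth variety $\bX$. For an
affinoid domain $V\subset X$ the morphism $\operatorname{Spec}\Ok(V)\to\bX$ is
flat, so the Gersten complex of $\bX$ maps to $\mathcal C_p^\bullet$. For an
algebraic cycle, $\{Z\}$ is therefore the image of the class of $Z$ under
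Bloch's formula, which we normalize by the signs of Lemma~\ref{lmasigns}. With
this normalization the sign in Proposition~\ref{propbloch} is $+$. Indeed, the
proof of Lemma~\ref{lmasigns}(b) applies on $\bX$, and it gives the sign $+$
for transversal coordinate subspaces. Forgetting supports, we obtain a
homomorphism of rings
\begin{equation}\label{eqcl}
\cl:\CH^*(\bX)\to\bigoplus_p
\frac{\{\text{closed $(p,p)$-forms on }X\}}{d'd''\A^{p-1,p-1}(X)}
\end{equation}
that commutes with pull-back.

\begin{proof}[Proof of Theorem~\ref{thmstar}]
Since $\lambda$ is multiplicative, Lemma~\ref{lmastar} and
Proposition~\ref{propbloch} give
\[
c(g_Z*g_W)=\lambda(\{Z\}\cup\{W\})=\lambda\{Z\cdot W\}.
\]
This is (a). Part (b) follows in the same way, because $c$ and $\lambda$
commute with pull-back.

In (c), the form $v$ in \eqref{eqstar} is smooth on the compact space $X$, has
bidegree $(\dim W,\dim W)$, and equals $g_Z$ near $|W|$. The forms $\omega_Z$
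and $d'd''v$ vanish near $|W|$ by Proposition~\ref{propdim}. Hence
\[
\int_Xg_Z*g_W=(\res g_W)(v)+\int_X\omega_Z\wedge g_W
=\int_Wg_Z+\int_X\omega_Z\wedge g_W
\]
by \eqref{eqmain}. The second equality in \eqref{eqrecip} follows from the
commutativity of $*$ and Stokes' formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmring}]
We regard $\T(p)$ and the sheaf $\mathcal Z^p$ of closed $(p,p)$-forms as
Zariski sheaves on $\bX$, by direct image. The terms of $\T(p)$ are acyclic,
since the analytification of each Zariski open set is paracompact. Let $s$ be a
second variable, and let $\widehat\K(p)$ be the complex of triples
\[
(k,\omega,\theta)\in\K_p[-p]\oplus\mathcal Z^p[-2p]\oplus\T(p)[s,ds],
\qquad\theta|_{s=0}=\lambda(k),\quad\theta|_{s=1}=\omega.
\]
This is the homotopy fibre product familiar from differential cohomology. The
sum of the $\widehat\K(p)$ is a sheaf of graded-commutative differential graded
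rings, functorial in $\bX$. We set
\[
\widehat{\CH}{}^p(\bX)=H^{2p}(\bX,\widehat\K(p)).
\]
The cup product makes these groups a commutative graded ring, and the first two
projections induce the ring homomorphisms $z$ and $\omega$.

The kernel of the projection onto the first two entries is quasi-isomorphic to
$\T(p)[-1]$, by integration in $s$. So the image of $(z,\omega)$ consists of
the pairs in which the form represents the image of the cycle class under
\eqref{eqcl}. By Lemma~\ref{lmapairs} it follows that $z$ is surjective, and
that $\omega(x)-\omega_Z=d'd''v$ for some $v$ whenever $Z$ represents $z(x)$
and $g_Z$ is a Green form. Then $g_Z+a(v)$ is the required Green form.

Let $\mathcal N(p)\subset\widehat\K(p)$ be the subcomplex where $k=0$.
Integration in $s$ is a quasi-isomorphism from $\mathcal N(p)$ to the shifted
cone of $\mathcal Z^p[-2p]\to\T(p)$. The terms of this cone in degrees below
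$2p$ are acyclic, so its hypercohomology in degree $2p$ is computed by global
sections. It is thus the space of $\beta\in\T^{2p-1}(p)(X)$ with $d\beta$
constant, modulo exact sections. By Lemma~\ref{lmareduce}(b) this is
$\widetilde\A^{p-1,p-1}(X)$, and $\omega$ corresponds to $d'd''$. The long
exact sequence of $\mathcal N(p)\to\widehat\K(p)\to\K_p[-p]$ now gives
\eqref{eqseq}.

Finally, $\widehat\K$ acts on the ideal $\mathcal N$ through the ring of pairs
$(\omega,\theta)$ with $\theta|_{s=1}=\omega$. The pairs $(\omega,\omega)$ form
a quasi-isomorphic subring of it. So $x$ acts on the cohomology of $\mathcal N$
as multiplication by $\omega(x)$, that is, $a(v)\,x=a(v\wedge\omega(x))$.
\end{proof}

\section{Proof of Theorem~\ref{thmflat}}

The proof combines a rigidity property of smooth forms with a torsion argument
of the kind used by Coleman, \cite{Col}. We give sets of $K$-points the
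topology defined by the absolute value.

\begin{lma}\label{lmarigid}
Let $\bX$ be proper, let $C$ be a smooth curve, and let $\omega$ be a smooth
form on $(C\times\bX)^{\rm an}$. For $P\in C(K)$ let $\omega_P$ be its
restriction to $\{P\}\times X$. Then $P\mapsto\omega_P$ is locally constant.
\end{lma}

\begin{proof}
Fix $P_0\in C(K)$ and $x\in X$. Let $B$ run through the closed discs around
$P_0$, and $V$ through the affinoid neighbourhoods of $x$. The sets $B\times V$
are compact neighbourhoods of $(P_0,x)$ and have no other common point, so they
form a basis of neighbourhoods. On one of them $\omega$ is given by a chart
with invertible functions $f_1,\dots,f_m$.

For $P$ close to $P_0$ we have $|f_j(P,\cdot)/f_j(P_0,\cdot)-1|<1$ on $V$, and
hence $|f_j(P,\cdot)|=|f_j(P_0,\cdot)|$. So the chart on $V$ formed by all
these $2m$ functions has its image in the diagonal of $\R^m\times\R^m$. On the
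diagonal the expressions for $\omega_P$ and $\omega_{P_0}$ coincide. Thus
$\omega_P=\omega_{P_0}$ in the interior of $V$, and the lemma follows from the
compactness of $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmflat}]
We first show that \eqref{eqcl} vanishes on $Z$. The classes algebraically
equivalent to zero are generated by the classes $\Gamma_*D$, where $C$ is a
smooth projective connected curve, $\Gamma\in\CH^p(C\times\bX)$, and $D$ is a
divisor of degree zero on $C$. Let $J$ be the Jacobian of $C$. Then
\[
\Phi:J(K)\to H^{2p}(X,\T(p)),\qquad D\mapsto\cl(\Gamma_*D),
\]
is a homomorphism into a real vector space.

If $\omega$ represents $\cl(\Gamma)$, then $\omega_P$ represents
$\cl(\Gamma_*P)$, since \eqref{eqcl} commutes with pull-back. By
Lemma~\ref{lmarigid} this class is a locally constant function of $P$. The
Abel-Jacobi map $C^{\dim J}\to J$ is \'etale at a general point, so it is open
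on $K$-points there. Hence $\Phi$ is constant on a non-empty open set, and
$\ker\Phi$ is open.

The quotient of $J(K)$ by an open subgroup is torsion. Indeed, by
uniformization, \cite{BL}, $J(K)$ contains the group of points of a formal
semi-abelian scheme, and the quotient is torsion because the value group of $K$
has rational rank one. The points of the special fibre form a torsion group,
because the residue field is an algebraic closure of a finite field, say of
characteristic $\ell$. In the kernel of reduction, $\ell^jb\to0$ for every $b$.

It follows that $\Phi=0$. So for a Green form $(\omega,g)$ for $Z$ we have
$\omega=d'd''v$ with $v$ smooth on $X$, and $(\omega,g)-a(v)$ is a Green form
with $\omega_Z=0$.

If $\omega_Z=\omega_W=0$, then \eqref{eqrecip} reads $\int_Wg_Z=\int_Zg_W$.
This is the symmetry. It also shows that the left-hand side does not depend on
$g_Z$.
\end{proof}

\section{Examples}

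\begin{ex}
Let $Z$ be the origin in the affine plane with coordinates $f_1,f_2$, and put
$u_i=\log|f_i|$. Let $\sigma$ be a smooth function of $u_1-u_2$ that is $0$ on
$(-\infty,-1]$ and $1$ on $[1,\infty)$. By \eqref{eqstar},
\[
g=-u_2\,d'd''(\sigma u_1)
\]
is a Green form for $Z$ with $\omega=0$. It is supported over the strip
$|u_1-u_2|\leq1$, and \eqref{eqmain} can be checked directly on a test function
$\eta$ that equals $\psi(u_2)$ near this strip:
\[
-\int g\wedge d'd''\eta
=\int_\R u_2\,\psi''(u_2)\int_\R
\frac{\partial^2(\sigma u_1)}{\partial u_1^2}\,du_1\,du_2
=\int_\R u_2\,\psi''(u_2)\,du_2=\psi(-\infty)=\eta(0).
\]
\end{ex}

The next example relates Green forms to locally free resolutions, the setting
of \cite{LW}.

\begin{ex}
By \eqref{eqcl}, every vector bundle $E$ on a smooth variety has a smooth
closed total Chern form $c(E)$, unique up to $\im d'd''$. Let $Z$ be a
subscheme of pure codimension $p$, and let $E_\bullet$ be a finite locally free
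resolution of $\Ok_Z$. In the Chow ring, $c_p(\Ok_Z)$ is $(-1)^{p-1}(p-1)!$
times the fundamental cycle, see \cite[Example~15.3.1]{Ful}. Since \eqref{eqcl}
is multiplicative, the fundamental cycle has a Green form $g$ with
\[
d'd''[g]+[Z]=\frac{(-1)^{p-1}}{(p-1)!}
\Big[\prod_kc(E_k)^{(-1)^k}\Big]^{p,p}.
\]
\end{ex}

\begin{ex}\label{exneron}
In Theorem~\ref{thmflat}, first let $\bX=C$ be a curve. The pairing
$\langle D,D'\rangle=g_D(D')$ is bi-additive and symmetric, it is locally
constant in the points of $D'$, and
$\langle\dv f,D'\rangle=-\log|f(D')|$. These are the defining properties of
N\'eron's local symbol, \cite{Ner}.

In general let $Z=\Gamma_*D$, where the cycle $\Gamma$ on $C\times\bX$ meets
$D\times\bX$ and $C\times W$ properly and the three have no common point. Take
$g_D$ and $g_W$ with $\omega_D=\omega_W=0$, and pull them back to the product.
Evaluating $\int g_D*g_\Gamma*g_W$ in two ways with Theorem~\ref{thmstar}, we
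find
\[
\langle\Gamma_*D,W\rangle=\int_{\Gamma\cdot(D\times\bX)}g_W
=\int_{\Gamma\cdot(C\times W)}g_D=\langle D,\Gamma^*W\rangle.
\]
So the local height of algebraically trivial cycles is the integral of a Green
form, as it is at an archimedean place.
\end{ex}

\section{Relation to the results of Liu and of
Gubler-K\"unnemann}\label{sectrel}

\subsection{The tropical cycle class}

Evaluate at $t=0$ and take the part of first degree $p$. This defines a
morphism from $\T(p)$ to the complex $(\A^{p,\bullet},d'')$, and it sends
$\lambda\{f_1,\dots,f_p\}$ to
\[
(-1)^p\,d'\log|f_1|\wedge\dots\wedge d'\log|f_p|.
\]
Up to sign this is the map used in \cite{Liu}, so for an algebraic cycle
$\omega_Z$ represents Liu's class. If $d''\eta=0$, then \eqref{eqmain} reduces
to his formula $\int_X\omega_Z\wedge\eta=\int_Z\eta$.

Theorem~\ref{thmmain} gives that formula already when $d'd''\eta=0$, and it
gives the correction term for every other test form. On a compact K\"ahler
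manifold the step from a cohomological identity to a potential would be made
with the $\partial\bar\partial$-lemma. Here it is made by keeping the
$dt$-component of $\lambda$.

\subsection{Divisors and local heights}

Let $s$ be a meromorphic section of a line bundle with a smooth metric, and let
$D=\dv s$. Then $-\log\|s\|$ is a Green form in the sense of
Definition~\ref{dfgreen}. Indeed, if $g$ is any Green form for $D$, then
$g+\log\|s\|$ extends smoothly across $|D|$ locally, by Lemmas~\ref{lmapairs}
and~\ref{lmasigns}(a). The extensions agree, since $X\setminus|D|$ is dense.

If $g_Z$ is of this kind and $g_W$ is a star product of such functions, then
\eqref{eqrecip} is the induction formula for the local height of $n+1$ smoothly
metrized divisors, cf.\ \cite{GK}. The theory of \cite{GK} also allows the
non-smooth metrics defined by models, which we do not treat. Its star products,
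on the other hand, need a divisor as one factor. Products of divisors miss, for
instance, the class of a plane in a four-dimensional quadric, whereas
Theorems~\ref{thmmain} and~\ref{thmstar} apply to all cycles.

\end{document}
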